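# The exact multiplicity in Steenrod's problem on the realization of cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-dimensional integral homology class of every space is represented by a stably complex manifold after multiplication by $\lfloor (n-1)/2\rfloor!$, and by a smooth oriented manifold after multiplication by the odd part of this number. Both multiplicities are optimal for every $n$. We also determine the optimal multiplicities for $l$-connected spaces, for all $n$ and $l$.

## 1. Introduction

Steenrod asked whether every class $x\in H_n(X;\mathbb Z)$ has the form $f_*[M]$ for a map $f\colon M\to X$ from a closed smooth oriented manifold. Thom [Th] showed that the answer is no, but that some multiple of $x$, depending only on $n$, has this form. Let $k_{SO}(n)$ be the least positive multiplier that works for all $X$ and $x$. Define $k_U(n)$ in the same way using stably complex manifolds. Brumfiel raised the problem of computing $k_{SO}(n)$ exactly in 1969; see [R1, §1] for the history.

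**Previous results.** Write $\nu_p$ for the $p$-adic valuation.

* Novikov [No] proved that $k_{SO}(n)$ is odd.
* Buchstaber [Bu], and independently Brumfiel in the oriented case, solved the stable problem. In particular, an $n$-dimensional class of an $l$-connected space is represented by a stably complex manifold after multiplication by
$$b(n,l)=\prod_p p^{\lfloor (n-l-2)/(2p-2)\rfloor},\qquad 0\le l\le n-2. \tag{1}$$
* The best bounds for arbitrary spaces are due to Rozhdestvenskii [R1]:
$$\nu_p\Bigl(\Bigl\lfloor \frac{n-1}2\Bigr\rfloor!\Bigr)\le \nu_p(k_U(n))\le \Bigl\lfloor\frac{n-3}{2p-2}\Bigr\rfloor .$$
The gap is unbounded at every prime: it equals $j-1$ for $n=2p^j$. He proved that the lower bound is exact for $n<2p^2+2p$. This gave $k_U(n)$ for $n<12$ and $k_{SO}(n)$ for $n<24$.

The sequel [R2] studies the analogous numbers for other homology theories, and describes their complete determination as in general intractable. We settle the problem for bordism in all dimensions.

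**Theorem A.** *For every $n\ge1$,*
$$k_U(n)=\Bigl\lfloor \frac{n-1}{2}\Bigr\rfloor!\,,$$
*and $k_{SO}(n)$ is the odd part of this number.*

The first previously unknown values are $k_U(12)=120$ and $k_{SO}(24)=155925$.

For a connective spectrum $F$ with $\pi_0F=\mathbb Z$, let $k_F(n,l)$ be the least positive integer that annihilates the cokernel of $F_n(X)\to H_n(X;\mathbb Z)$ for all $l$-connected CW complexes $X$.

**Theorem B.** *For $0\le l\le n-2$,*
$$k_{MU}(n,l)=k_{ku}(n,l)=\gcd\Bigl(\Bigl\lfloor \frac{n-1}{2}\Bigr\rfloor!\,,\ b(n,l)\Bigr).$$
*The odd part of this number is the optimal multiplicity for realization by oriented manifolds, whether smooth, PL or topological.*

Theorem A is trivial for $n=1$. Otherwise it is the case $l=0$ of Theorem B, since $\nu_p(k!)\le (k-1)/(p-1)$ for $k\ge1$.

One of the main questions of [R2] is for which $l$ the unstable multiplicity equals the stable one. Theorem B answers it for $MU_{(p)}$, for $KU_{(p)}$, and for $MSO_{(p)}$ with $p$ odd: equality holds exactly when
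$$l\ge n-1-(2p-2)\bigl(\nu_p(\lfloor (n-1)/2\rfloor!)+1\bigr).$$

**Method.** The essential new result is the factorial upper bound. The total Chern class is an infinite loop map [BLLMM]. From its Anderson dual we build a spectrum $E$ which realizes *every* $2m$-dimensional homology class of every space, and which maps to truncated $K$-theory with degree $(m-1)!$ (§3). We then replace this map by a map of the same degree to truncated complex bordism (§§4–5). This is possible because the map has high Adams filtration, and in high filtration bordism is controlled by its $v_1$-periodic part.

**Conventions.** For an interval $I$, the Postnikov truncation $\tau_I$ keeps the homotopy groups with degrees in $I$. The *degree* of a map of connective spectra is its effect on $\pi_0$. We write $A/A'$ for the cofibre of $A'\to A$, and $\mathbb Z_p$ for the $p$-adic integers. When a prime $p$ is fixed, $q=2p-2$.

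We use Anderson duality $I_{\mathbb Z}$; see [HS]. It is an exact contravariant involution on spectra with finitely generated homotopy groups. If these groups are free, then $\pi_iI_{\mathbb Z}V=\operatorname{Hom}(\pi_{-i}V,\mathbb Z)$. Also $I_{\mathbb Z}KU\simeq KU$. With $S\mathbb Q/\mathbb Z$ denoting the Moore spectrum, there is a natural isomorphism
$$\operatorname{Hom}\bigl((I_{\mathbb Z}V)_0(X),\mathbb Q/\mathbb Z\bigr)\cong (V\wedge S\mathbb Q/\mathbb Z)^0(X). \tag{2}$$

## 2. Duality and the lower bound

The multiplicity is the order of a single $k$-invariant. The use of $\mathbb Q/\mathbb Z$-duality and of the test space $Y$ below follows [R1, R2].

**Lemma 1.** *Let $l\ge 0$. Let $W$ be a spectrum whose homotopy groups are finitely generated, free, and concentrated in degrees $[l+2,n]$, with $\pi_nW=\mathbb Z$. Put $E=\Sigma^nI_{\mathbb Z}W$. Then $k_E(n,l)$ is the order of the last $k$-invariant*
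$$\kappa\in H^{n+1}(\Omega^\infty\tau_{<n}W;\mathbb Z)$$
*of the space $\Omega^\infty W$.*

*Proof.* Put $W'=\tau_{<n}W$. The cokernel of $E_n(X)\to H_n(X;\mathbb Z)$ is the image of
$$\partial\colon H_n(X;\mathbb Z)\to(\tau_{>0}E)_{n-1}(X).$$
This map is induced by the Anderson dual of the stable $k$-invariant $W'\to\Sigma^{n+1}H\mathbb Z$.

Let $Y=\Omega^\infty(\Sigma^{-1}W'\wedge S\mathbb Q/\mathbb Z)$. The stable $k$-invariant defines a class $\theta\in H^n(Y;\mathbb Q/\mathbb Z)$. By (2), the $\mathbb Q/\mathbb Z$-dual of $\partial$ is
$$[X,Y]\to H^n(X;\mathbb Q/\mathbb Z),\qquad g\mapsto g^*\theta .$$
Since $Y$ is itself $l$-connected, $k_E(n,l)$ is the order of $\theta$.

Let $j\colon Y\to\Omega^\infty W'$ be the natural map, which exhibits $Y$ as the fibre of rationalization. The Bockstein of $\theta$ is $\pm j^*\kappa$. The space $Y$ is rationally acyclic, so $\theta$ and $j^*\kappa$ have the same order.

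The fibre of $j$ is a connected product of rational Eilenberg–Mac Lane spaces. Hence $j^*$ is an isomorphism with any finite coefficients. The integral cohomology groups of $\Omega^\infty W'$ are finitely generated, so $j^*$ is injective on them. Thus $j^*\kappa$ and $\kappa$ have the same order. ∎

For $l=0$, the next proposition is Rozhdestvenskii's lower bound.

**Proposition 2.** *The number $\gcd(\lfloor (n-1)/2\rfloor!,\,b(n,l))$ divides $k_{ku}(n,l)$.*

*Proof.* Write $n=2k+\varepsilon$ with $\varepsilon\in\{1,2\}$. Fix $p$, and let $s$ be the $p$-adic valuation of the gcd. Then $s\le\nu_p(k!)$ and $n-qs\ge l+2$.

Take $W=\tau_{[n-qs,n]}\Sigma^nKU$, so that $\Sigma^nI_{\mathbb Z}W=\tau_{\le qs}ku$. By Lemma 1, the number $d=k_{ku}(n,l)$ kills $\kappa$. Hence some $u\in H^n(\Omega^\infty W;\mathbb Z)$ takes the value $d$ on the Hurewicz image $y$ of a generator of $\pi_nW$.

Put $h=k-s(p-1)$. By Legendre's formula, $h$ is at least the sum of the base-$p$ digits of $k$. It is congruent to that sum modulo $p-1$, and $h\le k$. Repeatedly splitting a term $p^i$ into $p$ terms $p^{i-1}$, we can therefore write $k=a_1+\dots+a_h$ with each $a_i$ a power of $p$.

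The complex
$$A=S^\varepsilon\wedge \mathbb{CP}^{a_1}\wedge\dots\wedge\mathbb{CP}^{a_h}$$
has its reduced cells in dimensions $[n-qs,n]$. The suspended product of the reduced Hopf bundles thus defines a map $g\colon A\to\Omega^\infty W$.

Since $A$ is a suspension, the image $g_*[A]$ of its top class is primitive in rational homology. By the Cartan–Serre theorem it is a rational multiple of $y$. Evaluating the top component of the Chern character gives $g_*[A]=\pm y/\prod a_i!$. Since $\langle g^*u,[A]\rangle$ is an integer, $\prod a_i!$ divides $d$. Finally,
$$\nu_p\Bigl(\prod a_i!\Bigr)=\sum\frac{a_i-1}{p-1}=s. \qquad ∎$$

## 3. The total Chern class and the upper bound

Boyer, Lawson, Lima-Filho, Mann and Michelsohn [BLLMM] proved that there are a connective spectrum $\mathfrak m$, with
$$\Omega^\infty\mathfrak m\simeq\prod_{i\ge1}K(\mathbb Z,2i)$$
as a space, and a map of spectra $c\colon\tau_{\ge2}KU\to\mathfrak m$ such that $\Omega^\infty c$ is the total Chern class. By Bott's theorem, $c$ is multiplication by $\pm(i-1)!$ on $\pi_{2i}$.

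**Proposition 3.** *For each $m\ge1$ there is a connective spectrum $E$ such that:*

* **(E1)** $\tau_{<m}E\simeq H\mathbb Z$;
* **(E2)** $\tau_{[m,3m/2)}E$ *is a finite wedge of suspensions of* $H\mathbb Z$;
* **(E3)** *there is a map $E\to\tau_{<2m}ku$ of degree $(m-1)!$;*
* **(E4)** $E_{2m}(X)\to H_{2m}(X;\mathbb Z)$ *is onto for every CW complex $X$.*

*Proof.* First we show that $V=\tau_{[2a,2b]}\mathfrak m$ is a wedge of suspensions of $H\mathbb Z$ whenever $a\le b<2a$. By the Freudenthal theorem, $\Sigma^\infty\Omega^\infty V\to V$ is a cohomology isomorphism in degrees at most $4a-2$. So the fundamental classes of $\Omega^\infty V\simeq\prod_{i=a}^bK(\mathbb Z,2i)$ are stable classes, and they split $V$.

In particular, $\tau_{(m,2m]}\mathfrak m\simeq\Sigma^{2m}H\mathbb Z\vee V'$. Define
$$W=\operatorname{cofibre}(V'\to\tau_{\le2m}\mathfrak m),\qquad E=\Sigma^{2m}I_{\mathbb Z}W .$$
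Then $\pi_{2m}W=\mathbb Z$ and $\tau_{<2m}W\simeq\tau_{\le m}\mathfrak m$, which gives (E1). The splitting of $\tau_{(m/2,m]}\mathfrak m$ gives (E2). Dualizing
$$\tau_{[2,2m]}KU\xrightarrow{c}\tau_{\le2m}\mathfrak m\to W$$
and adjusting the sign gives (E3).

The composite $\Omega^\infty\tau_{\le2m}\mathfrak m\to\Omega^\infty W\to\Omega^\infty\tau_{\le m}\mathfrak m$ is the projection of a product onto some of its factors. It has a section, so the second map has one too. Thus the last $k$-invariant of $\Omega^\infty W$ vanishes. Lemma 1 with $l=0$, applied to each component of $X$, gives (E4). ∎

The remaining ingredient is purely stable. It is proved in §5.

**Theorem C.** *Let $E$ be a connective spectrum satisfying (E1) and (E2). If there is a map $E\to\tau_{<2m}ku$ of degree $d$, then for every prime $p$ there is a map $E\to\tau_{<2m}MU_p^\wedge$ of degree $d$.*

*Proof of Theorem B, assuming Theorem C.* Let $X$ be a finite complex, and let $\Gamma$ be the cokernel of $MU_{2m}(X)\to H_{2m}(X;\mathbb Z)$. Replacing $MU$ by $\tau_{<2m}MU$ does not change $\Gamma$, since $(\tau_{\ge2m}MU)_{2m-1}(X)=0$. The corresponding cokernel for $\tau_{<2m}MU_p^\wedge$ is $\Gamma\otimes\mathbb Z_p$.

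By Proposition 3 and Theorem C, $(m-1)!$ kills $\Gamma\otimes\mathbb Z_p$ for every $p$. So it kills $\Gamma$. Every homology class comes from a finite complex, so the same holds for all $X$. Suspending $X$ gives the same bound in dimension $2m-1$.

Together with (1), this shows that $k_{MU}(n,l)$ divides the gcd in Theorem B. The orientation $MU\to ku$ shows that $k_{ku}(n,l)$ divides $k_{MU}(n,l)$. Proposition 2 now gives both equalities.

The smooth oriented multiplicity divides $k_{MU}(n,l)$ and is odd [No]. The PL and topological multiplicities divide the smooth one. Conversely, every closed oriented topological manifold has a fundamental class in $KO[1/2]$, by Sullivan's orientation and Kirby–Siebenmann theory [MM, KS]. So a class represented by such a manifold lifts to $ku_n(X)[1/2]$. Hence the odd part of $k_{ku}(n,l)$ divides the topological multiplicity. ∎

## 4. Tools for Theorem C

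Fix $p$ and $m$. Cohomology has $\mathbb F_p$ coefficients unless stated otherwise. Let $Q_0,Q_1$ be the Milnor operations in the Steenrod algebra $\mathcal A$, of degrees $1$ and $q+1$. We use the following standard facts.

**(F1)** The group $H^i(H\mathbb Z;\mathbb Z_p)=H^i(H\mathbb Z_p;\mathbb Z_p)$ is killed by $p$ for $i>0$ [Ca].

**(F2)** The first $k$-invariant of $k(1)=BP/(p,v_2,v_3,\dots)$ is a nonzero multiple of $Q_1$ [BM].

**(F3)** The Adams summand $\ell$ of $ku_{(p)}$ has $H^*\ell=\mathcal A/\mathcal A(Q_0,Q_1)$. The Koszul resolution of this module gives an Adams tower $\ell=\ell^0\leftarrow\ell^1\leftarrow\cdots$. Its maps are zero in cohomology, and its layers are
$$\ell^s/\ell^{s+1}=\bigvee_{j=0}^s\Sigma^{qj}H\mathbb F_p .$$
Up to signs, its first differential is $(u_j)_j\mapsto(Q_0u_j+Q_1u_{j-1})_j$.

**(F4)** The $Q_1$-homology of $H^*H\mathbb Z$ is zero, and that of $H^*\ell$ lies in even degrees (compare [Ad, Part III, §16]). Indeed, additively
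$$H_*H\mathbb Z=\mathbb F_p[\bar\xi_1,\bar\xi_2,\dots]\otimes\Lambda(\bar\tau_1,\bar\tau_2,\dots),$$
and $H_*\ell$ is obtained by omitting $\bar\tau_1$. The dual of $Q_1$ is the Koszul differential $\bar\tau_{i+1}\mapsto\pm\bar\xi_i^{\,p}$, where $\bar\xi_0=1$. For $p=2$, read $\bar\xi_i=\zeta_i^2$ and $\bar\tau_i=\zeta_{i+1}$, with $\zeta_i$ the conjugate Milnor generators.

### 4.1. Three elementary lemmas

**Lemma 4.** *Let $A$ be a spectrum such that $\pi_*A$ is a finitely generated free $\mathbb Z_p$-module. Suppose some map from $A$ to a wedge of suspensions of $H\mathbb F_p$ has kernel exactly $p\,\pi_*A$ on homotopy. Then $A$ is a wedge of suspensions of $H\mathbb Z_p$.*

*Proof.* By hypothesis, the reduction $\pi_iA\to\pi_iA/p$ is induced by a class in $H^i(\tau_{\le i}A;\pi_iA/p)$. So the $k$-invariant in $H^{i+1}(\tau_{<i}A;\pi_iA)$ is divisible by $p$. Inductively $\tau_{<i}A$ splits, so this group is killed by $p$, by (F1). Hence the $k$-invariant is zero. ∎

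**Lemma 5.** *Let $A^0\leftarrow A^1\leftarrow\cdots$ be a tower of spectra with layers $G^s=A^s/A^{s+1}$. Let $X$ be a spectrum such that*
$$[X,\Sigma^{-1}G^{s-1}]\xrightarrow{d_1}[X,G^s]\xrightarrow{d_1}[X,\Sigma G^{s+1}] \tag{3}$$
*is exact for all $s\ge1$. If $b\ge 1$ and $f\colon X\to A^0/A^{b+1}$ becomes null in $G^0$, then it becomes null in $A^0/A^b$.*

*Proof.* The map $f$ lifts to $A^1/A^{b+1}$. Suppose it lifts to $f_s\colon X\to A^s/A^{b+1}$, where $1\le s<b$. The projection of $f_s$ to $G^s$ is a cycle, so it equals $d_1g$ for some $g$.

Let $\delta\colon\Sigma^{-1}G^{s-1}\to A^s/A^{b+1}$ be the connecting map. Then $f_s-\delta g$ is another lift of $f$, and it lifts further to $A^{s+1}/A^{b+1}$. By induction, $f$ lifts to $A^b/A^{b+1}$. ∎

**Lemma 6.** *Let $X$ be a finite wedge of spectra $\Sigma^iH\mathbb Z$ with $i\ge0$, and let $b\ge1$. Every map $X\to\ell/\ell^{b+1}$ becomes null in $\ell/\ell^b$.*

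*Proof.* Let $(u_0,\dots,u_s)$ be a $d_1$-cycle, with $u_j\in H^{qj}X$. If $u_j$ is its last nonzero entry, then $Q_1u_j=0$. By (F4), $u_j=Q_1w$ for some $w$, and this forces $j>0$ because $X$ is connective.

Subtracting the boundary of $w$, placed in position $j-1$, removes $u_j$ and changes only $u_{j-1}$ besides. By induction, every cycle is a boundary for $s\ge1$, and every cycle is zero for $s=0$. The projection of the given map to $\ell/\ell^1$ is a cycle, hence zero. Now apply Lemma 5. ∎

### 4.2. Spectra spanned by monomials

We work with modules over $R=MU_p^\wedge$ [EKMM]. Choose polynomial generators of $\pi_*R$ that include the images $v_i$ of the Hazewinkel generators under Quillen's inclusion of $BP$. Put $v_0=p$.

Fix $h\ge2$ with $\deg v_{h+1}\ge2m$. Let $B$ be the quotient of $R$ by all the polynomial generators except $v_1,\dots,v_h$, so that $\pi_*B=\mathbb Z_p[v_1,\dots,v_h]$. The composite $BP_p^\wedge\to R\to B$ is an equivalence below degree $2m$. This gives a degree one map
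$$\tau_{<2m}B\to\tau_{<2m}MU_p^\wedge. \tag{4}$$

For $J=(j_2,\dots,j_h)$ with all $j_i\ge0$, put
$$v^J=\prod_i v_i^{j_i},\qquad |J|=\sum_i j_i,\qquad \|J\|=\deg(v^J)/q .$$
Since $\deg v_2=(p+1)q$, we have
$$\|J\|\ge3|J|. \tag{5}$$

Let $N$ be the largest integer with $qN<2m$. Let $\Omega$ be the set of formal monomials
$$\omega=v_0^av_1^bv^J,\qquad a\ge0,\quad b\in\mathbb Z,\quad \|J\|\le N,$$
partially ordered by comparing all exponents. An *up-set* is a subset closed under passing to larger elements. We evaluate monomials in the ring
$$\Lambda=\mathbb Z_p[v_1^{\pm1},v_2,\dots,v_h]\big/\bigl(v^J:\|J\|>N\bigr).$$

**Lemma 7.** *There is a functor $U\mapsto M(U)$ from up-sets of $\Omega$ to spectra with the following properties.*

1. *$\pi_*M(U)$ is naturally the $\mathbb Z_p$-span of $U$ in $\Lambda$.*
2. *$M(U\cup V)$ is the homotopy pushout of $M(U)\leftarrow M(U\cap V)\to M(V)$.*
3. *If $U'\subset U$ and $U\setminus U'$ is an antichain, then $M(U)/M(U')\simeq\bigvee_{\omega\in U\setminus U'}\Sigma^{\deg\omega}H\mathbb F_p$, compatibly with inclusions.*
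4. *If $U'\subset U$ and $U\setminus U'=\{v_1^i\omega:i\ge0\}$, then $M(U)/M(U')\simeq\Sigma^{\deg\omega}k(1)$.*
5. *For $P=\{b\ge0\}$ there is a degree one equivalence $\tau_{<2m}B\simeq\tau_{<2m}M(P)$.*

*Proof.* For $0\le i\le h$, form the doubly infinite sequence of $R$-modules
$$\cdots\xrightarrow{v_i}\Sigma^{\deg v_i}R\xrightarrow{v_i}R\xrightarrow{v_i}\Sigma^{-\deg v_i}R\xrightarrow{v_i}\cdots .$$
Smash these sequences together with $B$ over $R$. The result is a diagram $\omega\mapsto\Sigma^{\deg\omega}B$, indexed by all formal Laurent monomials in $v_0,\dots,v_h$, with arrows from larger monomials to smaller ones. For an up-set $U$ of Laurent monomials, let $\widetilde M(U)$ be the homotopy colimit over $U$.

A finite chain in $U\cup V$ lies in $U$ or in $V$, because its least element does. So $\widetilde M$ satisfies (2).

For the up-set $\langle\omega\rangle$ generated by a single monomial, $\widetilde M(\langle\omega\rangle)=\Sigma^{\deg\omega}B$. In $\pi_*B[v_0^{-1},\dots,v_h^{-1}]$, the span of $U\cap V$ is the intersection of the spans of $U$ and $V$. Also, an intersection of two singly generated up-sets is singly generated. Mayer–Vietoris and induction on the number of generators therefore identify $\pi_*\widetilde M(U)$ with the span of $U$ for finitely generated $U$. Filtered colimits give the general case.

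Let $Z$ be the set of monomials $v_0^av_1^bv^J$ with $a\ge0$, $b\in\mathbb Z$, $J\geq 0$ and $\|J\|>N$. Define
$$M(U)=\widetilde M(U\cup Z)/\widetilde M(Z).$$
Properties (1) and (2) follow. The map $B=\widetilde M(\langle1\rangle)\to M(P)$ gives (5).

In (3), each $U'\cup\{\omega\}$ is an up-set, and $M(U'\cup\{\omega\})/M(U')$ has a single homotopy group, $\mathbb F_p$. The wedge of these spectra maps to $M(U)/M(U')$ by an isomorphism on homotopy.

In (4), the pushout property identifies the quotient with
$$\widetilde M(\langle\omega\rangle)\Big/\widetilde M\Bigl(\bigcup_{i\ne1}\langle v_i\omega\rangle\Bigr).$$
This is the total cofibre of the cube of multiplications by the $v_i$ with $i\neq 1$. It equals $\Sigma^{\deg\omega}B/(p,v_2,\dots,v_h)=\Sigma^{\deg\omega}k(1)$. ∎

### 4.3. A filtered map from $K$-theory

Give $v_0^av_1^bv^J$ the *weight* $a+b+|J|$. For $s\in\mathbb Z$, let $U^s\subset\Omega$ consist of the monomials of weight at least $s$. Put
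$$T^s=M(U^s),\qquad G^s=T^s/T^{s+1}.$$
Then $\pi_*T^s$ has the $\mathbb Z_p$-basis
$$p^{\max(0,\;s-b-|J|)}\,v_1^bv^J,\qquad b\in\mathbb Z,\quad\|J\|\le N. \tag{6}$$
This basis is finite in each degree. Since $\mathbb Z_p$ is complete, $\operatorname{holim}_sT^s\simeq0$.

By Lemma 7(3), $G^s$ is a wedge of even suspensions of $H\mathbb F_p$. Only finitely many summands lie above any given degree, so the wedge is also a product.

**Lemma 8.** *There is a map $\sigma\colon\ell\to T^0$ with $\sigma_*(1)=1$. For each $s\ge0$ it is covered by a map $\ell^s\to T^s$.*

*Proof.* Let $\bar\ell$ be the cofibre of the unit $S\to\ell$, and put $X=\Sigma^{-1}\bar\ell$. To construct $\sigma$ we must show that the composite $X\to S\xrightarrow{1}T^0$ is null. It is null in $G^0$, because $X\to S$ is zero in cohomology.

We check that (3) is exact for the tower $T^\bullet$. List the pairs $(a,J)$ in order of nondecreasing $a+|J|$. Let $V_i$ be the up-set of monomials whose pair $(a,J)$ is not among the first $i$. The towers $M(U^\bullet\cap V_i)$ filter $T^\bullet$. By Lemma 7(3), they induce a filtration of the complex (3), which is finite on each of its three terms.

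By Lemma 7(4), each successive quotient tower is the Whitehead tower of an even suspension of $k(1)$. By (F2), each graded piece of (3) is therefore, up to units, of the form
$$H^{j-q-1}\bar\ell\xrightarrow{Q_1}H^{j}\bar\ell\xrightarrow{Q_1}H^{j+q+1}\bar\ell,\qquad j\text{ odd}.$$
This is exact by (F4), since $H^*\ell=\mathbb F_p\oplus H^*\bar\ell$ as a $Q_1$-module. So (3) is exact.

By Lemma 5, our composite is null in every $T^0/T^b$. The groups $[\Sigma X,T^0/T^b]$ are finite, and $T^0=\operatorname{holim}_bT^0/T^b$. The Milnor sequence shows that the composite is null. This gives $\sigma$.

Given $\ell^s\to T^s$, the composite $\ell^{s+1}\to\ell^s\to G^s$ is null, because its first map is zero in cohomology. This gives the next lift $\ell^{s+1}\to T^{s+1}$. ∎

## 5. Proof of Theorem C

We first map $E$ to a truncation of $T^s$ with $s$ large. We then remove the negative powers of $v_1$, first for small $\|J\|$ and then for large $\|J\|$.

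### Step 0. Two inequalities

Put $\mu=2m/q$, so that $N=\lceil\mu\rceil-1$. Define
$$t=\lceil\mu/2\rceil-1,\qquad r=\lceil3\mu/4\rceil-1,\qquad s=\max(0,r-1).$$
Thus $qt<m$ and $qr<3m/2$. We claim that
$$\|J\|\le t+1\ \Longrightarrow\ |J|\le s, \tag{7}$$
$$\|J\|\ge t+2\ \Longrightarrow\ \|J\|-|J|\ge N-s. \tag{8}$$

For (7), we may assume $J\ne0$. Then (5) gives $s\ge t-1\ge3|J|-2\ge|J|$.

For (8), put $D=\|J\|$. The hypothesis gives $\mu\le2D-2$. Hence
$$N-s\le\lceil\mu\rceil-\lceil3\mu/4\rceil+1\le\lceil\mu/4\rceil+1\le\lfloor D/2\rfloor+1 .$$
By (5), the integer $D-|J|$ is at least $2D/3$, which exceeds $D/2$. So it is at least $\lfloor D/2\rfloor+1$.

### Step 1. The given map has Adams filtration at least $s$

Projecting to the Adams summand gives a map $\lambda\colon E\to\tau_{<2m}\ell$ of degree $d$. We show that it lifts to $\tau_{<2m}\ell^s$. We may assume $r\ge2$, since otherwise $s=0$.

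The homotopy of $\ell/\ell^{r+1}$ lies in degrees at most $qr<3m/2$. So $\lambda$ induces a map $\tau_{<3m/2}E\to\ell/\ell^{r+1}$. Consider the cofibre sequence
$$\tau_{[m,3m/2)}E\to\tau_{<3m/2}E\to H\mathbb Z .$$
By (E2) and Lemma 6, the induced map to $\ell/\ell^r$ vanishes on the first term. It therefore factors through $H\mathbb Z$. By Lemma 6 again, it becomes null in $\ell/\ell^{r-1}=\ell/\ell^s$. The fibre of $\tau_{<2m}\ell\to\ell/\ell^s$ is $\tau_{<2m}\ell^s$, so the lift exists.

From now on a bar denotes the truncation $\tau_{[0,2m)}$. The spectra $M(U)$ have even homotopy, and inclusions of up-sets induce injections on homotopy. Hence this truncation preserves the cofibre sequences and pushouts of Lemma 7.

Combining the lift of $\lambda$ with Lemma 8, and using that $E$ is connective, we obtain
$$f\colon E\to\overline M(U^s),\qquad f_*(1)=d\cdot1\in\Lambda .$$

### Step 2. Removing negative powers with small $\|J\|$

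Consider the up-sets $P=\{b\ge0\}$ and $L=\{\|J\|\ge t+2\}$. For $i=s-1,s$, put
$$C^i=\overline M(U^i)\big/\overline M\bigl(U^i\cap(P\cup L)\bigr).$$
By (6) and (7), $\pi_*C^i$ has the basis
$$p^{\,i-b-|J|}\,v_1^bv^J,\qquad \|J\|\le t+1,\quad -\|J\|\le b<0 .$$
In particular, this homotopy lies in degrees $[0,qt]\subset[0,m)$. The natural map $\iota\colon C^s\to C^{s-1}$ is injective on homotopy, with image $p\,\pi_*C^{s-1}$.

By Lemma 7(2) and (3), $C^{s-1}/C^s$ is a wedge of suspensions of $H\mathbb F_p$, and the projection
$$\overline G^{\,s-1}\to C^{s-1}/C^s \tag{9}$$
has a section. By Lemma 4, $C^{s-1}$ is a wedge of suspensions of $H\mathbb Z_p$.

Multiplication by $p$ on $C^{s-1}$ becomes null in $C^{s-1}/C^s$. So it factors as $\iota\varphi$ for some $\varphi\colon C^{s-1}\to C^s$. The map $\varphi$ is an isomorphism on homotopy, hence an equivalence.

Let $g\colon E\to C^s$ be the projection of $f$. It factors through $\tau_{<m}E=H\mathbb Z$. It is zero on $\pi_0$, since $d\cdot 1$ lies in the span of $U^s\cap P$. So the components of $\varphi^{-1}g$ come from classes in $H^{>0}(H\mathbb Z;\mathbb Z_p)$, and (F1) gives
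$$\iota g=p\,\varphi^{-1}g=0 .$$

Thus $g$ factors through $\Sigma^{-1}(C^{s-1}/C^s)$. Using the section of (9), we see that $g$ is the projection of a composite
$$f'\colon E\to\Sigma^{-1}\overline G^{\,s-1}\to\overline M(U^s).$$
The middle spectrum has only odd homotopy, so $f'$ is zero on $\pi_0$. The difference $f-f'$ projects to zero in $C^s$. It therefore lifts to a map
$$f_1\colon E\to\overline M\bigl(U^s\cap(P\cup L)\bigr),\qquad (f_1)_*(1)=d\cdot1 .$$

### Step 3. Removing negative powers with large $\|J\|$

By Lemma 7(2), the target of $f_1$ is the pushout of
$$\overline M(U^s\cap P)\longleftarrow A'\xrightarrow{\ j\ }A,\qquad A'=\overline M(U^s\cap P\cap L),\quad A=\overline M(U^s\cap L).$$

Every monomial contributing to $\pi_*A$ satisfies $b+\|J\|\le N$ and $\|J\|\ge t+2$. By (8),
$$s-b-|J|\ \ge\ s-N+\|J\|-|J|\ \ge\ 0 .$$
By (6), it follows that
$$\pi_*\overline M(U^{s+1}\cap L)=p\,\pi_*A,\qquad \pi_*\overline M(U^{s+1}\cap P\cap L)=p\,\pi_*A'.$$
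Lemma 7(3) and Lemma 4 now show that $A$ and $A'$ are wedges of suspensions of $H\mathbb Z_p$.

On homotopy, $j$ is the inclusion of the span of part of a basis. So there is a map $\rho\colon A\to A'$ inducing a left inverse of $j_*$. Then $\rho j$ is an equivalence, and $(\rho j)^{-1}\rho$ is a retraction of $j$. Pushing out gives a retraction
$$\overline M\bigl(U^s\cap(P\cup L)\bigr)\to\overline M(U^s\cap P).$$
It fixes the class $d\cdot1$, which comes from $\overline M(U^s\cap P)$.

Using Lemma 7(5) and the map (4), we obtain the composite
$$E\xrightarrow{f_1}\overline M\bigl(U^s\cap(P\cup L)\bigr)\to\overline M(U^s\cap P)\to\overline M(P)\simeq\tau_{<2m}B\to\tau_{<2m}MU_p^\wedge .$$
It has degree $d$. This proves Theorem C, and hence Theorems A and B. ∎
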